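\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mhat}{\widehat{\mathcal{M}}}
\newcommand{\Phat}{\widehat{\mathcal{P}}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
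\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[Cubic fourfolds and their Hessians]{The moduli space of cubic fourfolds via the Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hessian of a cubic fourfold $X$ cuts out a divisor $D\in|-2K_X|$. We prove that $(X,\frac12D)$ is klt exactly when $X$ has simple singularities, and log canonical exactly when $X$ is GIT semistable and lies off the indeterminacy curve of the period map. We then study the normalized moduli spaces of the pairs $(X,cD)$. For $0<c<\frac12$ we determine all the K-moduli spaces: they lead from the GIT quotient to the Baily--Borel compactification, with a single wall at $c=\frac17$. For $c$ slightly larger than $\frac12$, the moduli space of stable pairs is a semitoroidal compactification of the period space of cubic fourfolds.
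\end{abstract}
\maketitle

\section{Introduction}

The moduli space of cubic fourfolds has two standard compactifications. The GIT quotient $\Mbar$, described by Laza \cite{La09}, parametrizes geometric objects, but the period map is undefined along a curve $\chi\subset\Mbar$. The Baily--Borel compactification $\cP^*$ of the period space $\cP$ is adapted to Hodge theory, but even $\cP$ contains a divisor $\cC$ whose points are not periods of cubics. By theorems of Voisin \cite{Vo}, Laza \cite{La10} and Looijenga \cite{Lo09}, the two spaces are related by an explicit birational transformation. One would like a moduli problem which explains this transformation, and a compactification by degenerations of cubics on which the period map is regular.

For $K3$ surfaces of degree two both wishes have been fulfilled, by means of the pairs $(\bP^2,cC)$ with $C$ the branch sextic. For $c<\frac12$ their K-moduli spaces connect the GIT and Baily--Borel compactifications (Ascher--DeVleming--Liu \cite{ADL}). For $c=\frac12+\epsilon$ the stable pairs give a semitoroidal compactification (Alexeev--Engel--Thompson \cite{AET}); see also \cite{ABB}. All of this rests on the log Calabi--Yau pair $(\bP^2,\frac12C)$. A cubic fourfold comes with no branch divisor, and the K-moduli space of the cubics alone is just $\Mbar$, by a theorem of Liu \cite{Liu}.

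We show that the role of the branch sextic is played by the Hessian. For a cubic fourfold $X=(f=0)$, the determinant $H_f=\det(\partial_i\partial_jf)$ has degree $6$. It cuts out a divisor $D_X\in|-2K_X|$, so that $K_X+\frac12D_X\sim_\bQ0$. Our first result says that the singularities of this pair detect stability.

\begin{theorem}\label{main1}
Let $X\subset\bP^5$ be any cubic fourfold.
\begin{itemize}
\item[i)] $(X,\frac12D_X)$ is klt if and only if $X$ has at worst simple isolated singularities.
\item[ii)] $(X,\frac12D_X)$ is semi-log canonical if and only if $X$ is semistable and its image in $\Mbar$ does not lie on $\chi$.
\end{itemize}
\end{theorem}

Semi-log canonical (slc) includes here the conditions that $X$ is reduced and that $H_f$ vanishes on no component of $X$. Semistable cubics are normal, so the pairs in ii) are in fact log canonical.

For rational $0<c<\frac12$, the pair $(X,cD_X)$ with $X$ smooth is then K-stable. Let $\cM_c$ be the normalization of the closure of these pairs in the K-moduli space of log Fano pairs. Let $\lambda$ be the Hodge bundle on $\cP$.

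\begin{theorem}\label{main2}
For every rational $0<c<\frac12$, the period map induces an isomorphism
\[
\cM_c\cong\Proj\bigoplus_k H^0\Bigl(\cP,\ k\Bigl(\lambda+\frac{1-2c}{2+16c}\,\cC\Bigr)\Bigr),
\]
where $k$ runs over the sufficiently divisible integers. Moreover:
\begin{itemize}
\item[i)] For $c<\frac17$, $\cM_c$ is the Kirwan blow-up $\Mhat$ of $\Mbar$ at the determinantal cubic.
\item[ii)] For $c>\frac17$, $\cM_c$ is Looijenga's semitoric compactification $\Phat$. Its open subset $\cP$ is the locus where $(X,\frac12D)$ is klt.
\item[iii)] The wall crossing at $c=\frac17$ flips the strict transform of $\chi$. The pairs which appear are supported on the cone over the chordal cubic threefold.
\item[iv)] Every point of every $\cM_c$ is represented by a K-semistable pair consisting of a cubic in $\bP^5$ and a sextic section of it (see table \ref{table}).
\end{itemize}
\end{theorem}

In particular every point of the period space, including those of $\cC$, is realized by a klt pair supported on a cubic fourfold. Now let $\cM_+$ be the normalization of the closure of the pairs $(X,(\frac12+\epsilon)D_X)$, with $X$ smooth and $0<\epsilon\ll1$, in the moduli space of KSBA stable pairs.

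\begin{theorem}\label{main3}
The period map identifies $\cM_+$ with a semitoroidal compactification of $\cP$. In particular it extends to a morphism $\cM_+\to\cP^*$, which is an isomorphism over $\cP$.
\end{theorem}

Thus, as $c$ grows from $0$ to $\frac12+\epsilon$, one moduli problem produces the whole chain
\[
\Mbar\longleftarrow\Mhat\longrightarrow\cM_{1/7}\longleftarrow\Phat\longrightarrow\cP^*\longleftarrow\cM_+ .
\]
Theorem \ref{main2} is the form taken for cubic fourfolds by the Hassett--Keel--Looijenga program of Laza--O'Grady \cite{LO}. We do not compute the semifan in Theorem \ref{main3}.

The link between the Hessian and the periods is the rational map from the variety of lines to $X$ studied by Gounelas--Kouvidakis \cite{GK}. We find that it carries the Calabi--Yau volume form of $(X,\frac12D_X)$ to the symplectic volume form. Hessians of cubic fourfolds were studied from another point of view in \cite{BFP}, and the double cover of a cubic surface branched along its Hessian in \cite{Ik}. A different criterion for stability in terms of singularities, through minimal exponents, is due to Park \cite{Pa}. We use the theorems of Laza, Looijenga and Liu, and do not reprove them.

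The paper is organized as follows. Section \ref{slines} proves the identity of volume forms, and section \ref{ssing} turns it into a test for singularities. Section \ref{schi} computes the limits of the Hessian along $\chi$, and section \ref{sK} studies their K-stability. Section \ref{sKSBA} treats stable pairs. The three theorems are deduced in section \ref{sproofs}, and section \ref{sremarks} contains some complements.

\subsection{Notations and conventions}
We work over $\bC$. An \emph{arc} is a germ of a smooth algebraic curve with local parameter $t$. The symbol $\doteq$ means equality up to a nonzero absolute constant, and $\asymp$ means that the ratio is bounded above and below as $t\to0$.

As in \cite{La09}, $\cM\subset\Mbar$ is the moduli space of cubics with simple singularities. These cubics are stable, and $\dim(\Mbar\setminus\cM)=3$. The point $\omega\in\chi$ is the secant variety of the Veronese surface, called the determinantal cubic. Equations for $\chi$ are recalled in \eqref{eqchi}. We write $\cP=\bD/\Gamma$, and $\cC\subset\cP$ is the reduced Hassett divisor of discriminant $2$. Let $\Omega$ be the standard generator of $K_{\bP^n}(n+1)$. For smooth $X$ the class $\sigma_f=\Res(\Omega/f^2)$ spans $H^{3,1}(X)$, and $\|\sigma_f\|$ is its Hodge norm. We use the following known facts.
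\begin{itemize}
\item[(P1)] The period map identifies $\cM$ with $\cP\setminus\cC$. The rule $P\mapsto P(f)\sigma_f^{k}$ identifies the $\SL(6)$-invariants of degree $2k$ with the sections of $k\lambda$ on $\cP\setminus\cC$ (\cite{La10,Lo09}).
\item[(P2)] There is a small projective modification $\Phat\to\cP^*$, an isomorphism over $\cP$, on which the closure $\overline\cC$ is $\bQ$-Cartier and relatively ample. The period map extends to an isomorphism $\Mbar\setminus\chi\cong\Phat\setminus\overline\cC$ (\cite{Lo03,La10,Lo09}).
\item[(P3)] Let $\cB$ be the blow-up of the space of semistable cubics along the orbit of the determinantal cubic, with exceptional divisor $E$, and let $\Mhat$ be its GIT quotient \cite{Ki}. The quotient of $E$ is the GIT quotient of plane sextics. The period map sends it birationally onto $\cC$ (\cite[\S4.4]{Ha}, \cite{La10}).
\item[(P4)] Along an arc in $\cP^*$ with generic point in $\cP$, a local generator of a multiple of $\lambda$ has Hodge norm $\asymp|\log|t||^e$. Here $e=0$ if the limit lies in $\cP$, and $e>0$ otherwise. This is a case of the nilpotent orbit theorem.
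\end{itemize}
For singularities of pairs we refer to \cite{Ko}. From the theory of K-stability \cite{Xu} we use the valuative criterion, the openness of K-semistability, and the existence of projective K-moduli spaces on which the CM line bundle is ample.

\section{The Hessian and the variety of lines}\label{slines}

Let $\eta_f=\Res(\Omega/f)$, a generator of $K_X(3)$. For a section $h$ of $\cO_X(6)$, the quotient $\eta_f^2/h$ is a rational bicanonical form with polar divisor $D=(h=0)$. Its absolute value is a measure on $X$, and we put
\[
\vol(f,h)=\int_X|\eta_f^2/h|,\qquad \vartheta_f=\eta_f^2/H_f .
\]
If $X$ is normal, $\vol(f,h)$ is finite exactly when $(X,\frac12D)$ is klt.

Let $X$ be general and let $F$ be its variety of lines. By \cite{BD} we may regard $\sigma_f$ as a symplectic form on $F$. For general $\ell\in F$ there is a unique plane tangent to $X$ along $\ell$, and it cuts out $2\ell+\ell'$ with $\ell'\ne\ell$. The map
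\[
\psi:F\dashrightarrow X,\qquad \ell\mapsto\ell\cap\ell'
\]
is dominant of degree $24$ \cite{GK}.

\begin{proposition}\label{volume}
For general $f$ we have $\psi^*\vartheta_f\doteq(\sigma_f\wedge\sigma_f)^{\otimes2}$. Consequently
\begin{equation}\label{eqvol}
\vol(f,H_f)\doteq\|\sigma_f\|^4 .
\end{equation}
\end{proposition}

\begin{proof}
The variety $F$ is the zero locus of the section $f$ of a rank $4$ bundle on the Grassmannian, and adjunction gives a nowhere vanishing $4$-form $\nu_f$ on it. Both $\nu_f$ and $\sigma_f\wedge\sigma_f$ have degree $-4$ in $f$. Their ratio is an invertible function on the complement of the irreducible discriminant hypersurface in $\bP^{55}$, so it is constant. It thus suffices to show that $\psi^*\vartheta_f\doteq\nu_f^2$ at a general $\ell$. Both sides are $\SL(6)$-equivariant of degree $-8$ in $f$, so we may choose coordinates freely.

Since $\ell$ is of the first type, we can take $\ell=\langle e_0,e_1\rangle$, $\psi(\ell)=e_0$, and
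\[
f=x_0^2x_2+x_0x_1x_3+x_1^2x_4+x_0Q_0+x_1Q_1+R,
\]
with $Q_0,Q_1,R$ forms in $x_2,\dots,x_5$. The tangent plane is $\langle\ell,e_5\rangle$. The condition $\psi(\ell)=e_0$ says that $Q_0(e_5)=0$ and $\beta:=Q_1(e_5)\neq0$. Let $\alpha$ be the coefficient of $x_4x_5$ in $Q_0$. The Hessian matrix of $f$ at $e_0$ is that of the quadric $\partial_0f=2x_0x_2+x_1x_3+Q_0$. Hence, in the chart $x_0=1$,
\[
H_f(e_0)=-4\alpha^2,\qquad \eta_f(e_0)=\pm\,dx_1\wedge dx_3\wedge dx_4\wedge dx_5 .
\]
The Gauss map of $X$ is finite, so $H_f$ does not vanish identically on $X$, and $\alpha\ne0$.

The tangent space $T_\ell F$ consists of the first order deformations
\[
(x_2,x_3,x_4,x_5)=(px_1,\ qx_1-px_0,\ -qx_0,\ ux_0+vx_1).
\]
The value of $\nu_f$ at $\ell$ depends only on the first three terms of $f$, so $\nu_f\doteq dp\wedge dq\wedge du\wedge dv$. Each line contains its image under $\psi$, whence
\[
\psi^*dx_3=-dp,\qquad\psi^*dx_4=-dq,\qquad\psi^*dx_5=du .
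\]
It remains to find $\partial x_1/\partial v$. We work modulo $v^2$ with $\ell_v=\langle e_0,e_1+ve_5\rangle$. At the point $x_0e_0+x_1(e_1+ve_5)$ we have $df(e_5)=2\beta vx_1^2$ and $df(ve_4)=vx_1^2$. So the tangent plane along $\ell_v$ is spanned by $\ell_v$ and $w=e_5-2\beta ve_4$. The residual line meets $\ell_v$ where the linear form $df_w$ vanishes, that is, where
\[
-2\alpha\beta v\,x_0+(\beta+O(v))\,x_1=0 .
\]
Thus $\partial x_1/\partial v=2\alpha$. The Jacobian of $\psi$ is $\pm2\alpha$, and
\[
\psi^*\vartheta_f=-(dp\wedge dq\wedge du\wedge dv)^{\otimes 2}.
\]
Formula \eqref{eqvol} follows by integration and the Fujiki relation.
\end{proof}

In particular $\psi$ lifts to the double cover of $X$ branched along $D_X$, which is a singular Calabi--Yau fourfold.

\section{Singularities of Hessian pairs}\label{ssing}

The singularities of a limit of Calabi--Yau pairs can be read from the growth of the volume. The following lemma is standard; compare \cite[\S8]{BJ}.

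\begin{lemma}\label{growth}
Let $\cX$ be a flat projective family with connected fibers over an arc. Assume that $\cX$ is normal, or is a family of hypersurfaces. Let $\vartheta$ be a relative rational bicanonical form with divisor $-\cD$, where $\cD$ is effective, and assume that $(X_t,\frac12D_t)$ is klt for $t\neq0$. Then
\[
\int_{X_t}|\vartheta|\asymp|t|^{-2a}\,\bigl|\log|t|\bigr|^b\qquad\text{for some }a,b\geq0 .
\]
We have $a=0$ if and only if $(X_0,\frac12D_0)$ is slc, and $a=b=0$ if and only if it is klt.
\end{lemma}

\begin{proof}
On a log resolution $\cX'$, write the pull-back of $K_\cX+\frac12\cD$ as $K_{\cX'}+\sum b_iE_i$, and the fiber as $\sum m_iE_i$. The horizontal $b_i$ are less than $1$. Let $\gamma$ be the minimum of $(1-b_i)/m_i$ over the vertical $E_i$. Integration in monomial charts gives the estimate with $a=1-\gamma$, and with $b+1$ equal to the largest number of $E_i$ which compute $\gamma$ and have a common point.

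A component of the fiber of the normalization of $\cX$ has $b_i\geq0$, with strict inequality if it lies in the conductor. So $\gamma\le1$, with equality exactly when $\cX$ is normal and $(\cX,\frac12\cD+X_0)$ is log canonical. In that case the union of the $E_i$ computing $\gamma$ is connected, by the Koll\'ar--Shokurov connectedness theorem and the connectedness of $X_0$. Hence $b=0$ exactly when the pair is plt. We conclude by adjunction and its inversion \cite[Ch.~4 and \S7.3]{Ko}.
\end{proof}

\begin{lemma}\label{hodgenorm}
Let $f_t$ be an arc of nonzero cubic forms, smooth for $t\neq0$. Then $\|\sigma_{f_t}\|\asymp|t|^{-a}|\log|t||^b$ with $a,b\geq0$. We have $a=0$ if and only if $f_0$ is semistable with image outside $\chi$, and $a=b=0$ if and only if $f_0$ has at worst simple singularities.
\end{lemma}

\begin{proof}
Let $p\in\Phat$ be the limit of the periods.

Suppose that $p\notin\overline\cC$, so that $p$ is also the limit of the arc in $\Mbar\setminus\chi$. Choose an invariant $P$ of sufficiently divisible degree $2k$ with $P(p)\neq0$. The identification of line bundles in (P1) extends over $\Mbar\setminus\chi$, since the complement of $\cM$ has codimension at least $2$. So $P\sigma^k$ generates $k\lambda$ at $p$, and (P4) gives
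\[
|P(f_t)|\,\|\sigma_{f_t}\|^k\asymp\bigl|\log|t|\bigr|^e ,
\]
with $e=0$ exactly when $p\in\cM$. If $f_0$ is semistable, its image is $p$, so $P(f_0)\neq0$ and $a=0$. If $f_0$ is unstable, then $P(f_0)=0$ and $a>0$.

Suppose that $p\in\overline\cC$. Then $f_0$ is unstable or maps to $\chi$. The class $\lambda+\epsilon\overline\cC$ is ample for small rational $\epsilon>0$, so some multiple has a section which does not vanish at $p$. By (P1) this section is $P\sigma^k$ for an invariant $P$. As a section of $k\lambda$ it has a pole along our arc. Since $P(f_t)$ is bounded, $a>0$.
\end{proof}

\begin{corollary}\label{kltlocus}
Consider an arc of general cubics, and any family as in lemma \ref{growth} which extends the pairs $(X_t,D_{X_t})$ and has $(X_0,\frac12D_0)$ slc. Under the correspondence $\vartheta_f\leftrightarrow\sigma_f^4$, the form $\vartheta$ corresponds to a generator of the pull-back of $4\lambda$ from $\cP^*$. The pair $(X_0,\frac12D_0)$ is klt if and only if the limit of the periods lies in $\cP$.
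\end{corollary}

\begin{proof}
After a base change, $\vartheta$ corresponds to $t^m$ times a generator. By \eqref{eqvol} and (P4), its volume is $\asymp|t|^m|\log|t||^e$, with $e=0$ exactly when the limit lies in $\cP$. Now apply lemma \ref{growth}.
\end{proof}

\section{Hessian pairs along the curve $\chi$}\label{schi}

We identify $\bC^6$ with the space $\Sym^2U$ of symmetric $3\times3$ matrices, where $U=\bC^3$. Write a matrix as $M+s$, with $M$ traceless and $s$ a scalar, and put $I=\frac12\tr M^2$ and $J=\det M$. Let $R_n$ be the space of binary forms of degree $n$. As a representation of $\mathrm{SO}(3)=\PGL(2)$, the space of traceless matrices is $R_4$, and $I,J$ are the two invariants of a binary quartic. The threefold $T=(J=0)\subset\bP^4$ is the chordal cubic. According to \cite{La09}, the closed orbits over $\chi$ are those of
\begin{equation}\label{eqchi}
f_{a,\delta}=\det(M+as)+\delta s^3=J-asI+(a^3+\delta)s^3,\qquad(a,\delta)\neq(0,0).
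\end{equation}
The point $\omega$ is given by $\delta=0$.

\begin{lemma}\label{hesschi}
Modulo $f_{a,\delta}$ we have $H_{f_{a,\delta}}\doteq\delta^2s^4I$.
\end{lemma}

\begin{proof}
By invariance we may take $M$ diagonal, with entries $m_j=\rho^jz+\rho^{-j}w$, where $\rho$ is a primitive cube root of $1$. Then $J=z^3+w^3$ and $I=3zw$, and the Hessian matrix splits into blocks. The three off-diagonal variables contribute
\[
\textstyle\prod_j-2(m_j+as)=-8\det(M+as)\equiv8\delta s^3 .
\]
The remaining block gives the Hessian of the plane cubic $z^3+w^3+(a^3+\delta)s^3-3azws$. Modulo this cubic it equals $216\,\delta\,zws$.
\end{proof}

\subsection{The determinantal cubic}
The cubic $X_\omega=(\det=0)$ consists of the products $pq$ with $p,q\in U$, so $X_\omega=\Sym^2\bP^2$. A cubic form $G$ restricts on the Veronese surface to the plane sextic $g(p)=G(p^2)$. The partials of $\det$ generate the ideal of this surface, so $G\mapsto g$ identifies the normal space of the orbit of $\det$ with $\Sym^6U^*$. For a sextic $g$, write $g(xp+yq)=\sum_i g_i(p,q)\,x^{6-i}y^i$, and put
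\[
h_g(pq)=g_3^2-4g_1g_5\ \in H^0(X_\omega,\cO(6)).
\]
Since $h_g(p^2)=256\,g(p)^2$, the section $h_g$ is nonzero for $g\neq0$, and the pair $(X_\omega,(h_g=0))$ determines the curve $C_g=(g=0)$.

\begin{proposition}\label{hessdet}
Regard $f\mapsto H_f \bmod f$ as a section of the vector bundle with fibers $H^0(X,\cO_X(6))$. It vanishes to order two along the orbit of $\det$, and its leading term in the normal direction $g$ is $\doteq h_g$.
\end{proposition}

\begin{proof}
The section vanishes on the orbit by lemma \ref{hesschi}. The $\SL(3)$-module $H^0(X_\omega,\cO(6))=\Sym^2(\Sym^6U^*)$ is the sum of four distinct irreducible modules, given by the partitions $(12)$, $(10,2)$, $(8,4)$, $(6,6)$. None of them is $\Sym^6U^*$, so the linear term vanishes. Moreover, the equivariant quadratic maps from $\Sym^6U^*$ to this module form a space of dimension $4$.

We test these maps on $g=Q^3$, where $Q$ is the standard quadratic form on $U$. This is the direction of the cubic $s^3$. Write $Q(xp+yq)=Ax^2+Bxy+Cy^2$, and put $u=AC$, $v=B^2$. The products $g_ig_{6-i}$ for $i=0,\dots,3$ are
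\[
u^3,\qquad 9u^2v,\qquad 9u(u+v)^2,\qquad v(6u+v)^2 .
\]
They are linearly independent. So the four maps $g\mapsto g_ig_{6-i}$ form a basis, and an equivariant quadratic map is determined by its value at $Q^3$. At the point $pq$ we have $s=B/6$ and $I=(12u+v)/48$. Hence $h_{Q^3}=v^2(12u+v)\doteq s^4I$, and lemma \ref{hesschi} finishes the proof.
\end{proof}

\begin{lemma}\label{voldet}
If $C_g$ is smooth, then $\vol(\det,h_g)\doteq\bigl(\int_{\bP^2}|\Omega^2/g|\bigr)^2$.
\end{lemma}

\begin{proof}
Let $W\subset\bP(U\oplus U)$ be the smooth sextic fourfold defined by
\[
\Phi(p,q)=g(p+q)-g(p-q)=2(g_1+g_3+g_5),
\]
and let $\nu=\Res(\Omega/\Phi)$. The fibers of $(p,q)\mapsto pq$ are generically unions of orbits of the action $(\tau p,\tau^{-1}q)$. Let $\theta$ be the vector field generating this action. The contraction of the volume form of $U\oplus U$ with $\theta$ is a constant multiple of the pull-back of the residue form on the affine cone over $X_\omega$, because both are invariant under $\SL(3)\times\bC^*$, which has a dense orbit. Hence the pull-back of $\eta_{\det}$ to $W$ is $\doteq(\theta\Phi)\,\nu$. Now $\theta\Phi=8(g_1-g_5)$, and $(g_1-g_5)^2=h_g$ on $W$. So the generically finite map $W\dashrightarrow X_\omega$ pulls $\eta_{\det}^2/h_g$ back to a constant multiple of $\nu^2$.

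Next consider $W\dashrightarrow\bP^2\times\bP^2$, $(p,q)\mapsto([p+q],[p-q])$. In the coordinates $p+q=(1,y)$, $p-q=r(1,y')$, the equation of $W$ is $g(y)=r^6g(y')$, and
\[
\nu^2\doteq\frac{(dy\wedge dy')^2}{r^6g(y')^2}=\frac{(dy\wedge dy')^2}{g(y)\,g(y')}.
\]
The degrees of the two maps do not depend on $g$, so the lemma follows by integration.
\end{proof}

\subsection{The cone over the chordal cubic}
The quadratic forms in $M$ contain one copy of $R_8$, and the cubic forms contain one copy of $R_{12}$. On $\cA=\bC^2\times R_8\times R_{12}$ we consider the family
\begin{equation}\label{eqchart}
f=\det(M+as)+\delta\,\bigl(s^3+s\,u_8(M)+u_{12}(M)\bigr).
\end{equation}
For $\delta=0$ and $a\ne0$ this cubic is determinantal. By proposition \ref{hessdet},
\[
h=\delta^{-2}H_f \bmod f
\]
is therefore regular on all of $\cA$. For $u=(u_8,u_{12})=0$ we have $h\doteq s^4I$. The family is $\SL(2)$-equivariant. It is also equivariant for the action
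\begin{equation}\label{eqaction}
\tau\cdot(a,\delta,u_8,u_{12})=(\tau a,\ \tau^3\delta,\ \tau^{-2}u_8,\ \tau^{-3}u_{12}),
\end{equation}
which replaces $(f,h)$ by $\bigl(f(M,\tau s),\ \tau^{-4}h(M,\tau s)\bigr)$.

For $a=\delta=0$ the cubic is the cone $X_T$ over $T$, and we write $h_u$ for $h$. By \eqref{eqaction}, the pairs with $u=0$ and the pairs with $a=\delta=0$ all degenerate isotrivially to
\begin{equation}\label{eqwall}
(X_T,D_T),\qquad D_T=4(s=0)+(I=0).
\end{equation}
In particular $h_u\neq0$. We call $u$ \emph{semistable} if it is not in the null cone of $\SL(2)$. This means that there is no point of $\bP^1$ where $u_8$ vanishes to order $>4$ and $u_{12}$ to order $>6$.

\begin{table}[htb]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|l|l|l|c|}
\hline
Type&$X$&Equation of $D$&Condition&K-semistable for\\
\hline\hline
(a)&semistable&$H_f$&$[X]\notin\chi$&$0\le c<\frac12$\\
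\hline
(b)&$X_\omega$&$h_g$&$(\bP^2,\frac12C_g)$ lc&$0\le c<\frac12$\\
\hline
(c)&$(f_{a,\delta}=0)$&$s^4I$&$(a,\delta)\ne0$&$0\le c\le\frac17$\\
\hline
(d)&$X_T$&$h_u$&$u$ semistable&$\frac17\le c<\frac12$\\
\hline
\end{tabular}
\vspace{0.1cm}
\caption{The limit pairs. The last column is proposition \ref{ranges}.}\label{table}
\end{table}

\begin{proposition}\label{lc}
If $(X,D)$ is of type (a), (b) or (d) in table \ref{table}, then $(X,\frac12D)$ is log canonical.
\end{proposition}

\begin{proof}
For type (a), take an arc of general cubics through $X$, and combine \eqref{eqvol} with lemmas \ref{hodgenorm} and \ref{growth}. For type (b), take an arc of smooth sextics through $g$. Lemma \ref{growth} shows that $\int|\Omega^2/g_t|$ grows at most logarithmically. By lemma \ref{voldet} so does $\vol(\det,h_{g_t})$, and we apply lemma \ref{growth} again.

For type (d), take the arc $(t,0,u(t))$ in $\cA$, where $u(t)$ is a general arc through $u$, and let $(f_t,h_t)$ be the corresponding pair. It is obtained from the pair at $(1,0,t^2u_8,t^3u_{12})$ by \eqref{eqaction} with $\tau=t$. Therefore
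\[
\vol(f_t,h_t)\doteq|t|^2\vol(\det,h_{g_t})\doteq\Bigl(|t|\int_{\bP^2}|\Omega^2/g_t|\Bigr)^2,
\]
where $g_t$ is the restriction of $s^3+t^2su_8+t^3u_{12}$ to the Veronese surface. On that surface $s=Q/3$. The expression in parentheses is the volume of the pair formed by the surface $(Q/3=tz)\subset\bP(1,1,1,2)$ and one half of the curve $(z^3+zu_8+u_{12}=0)$.

At $t=0$ the surface is $\bP(1,1,4)$, and the curve is a Weierstrass curve missing the vertex. This pair is log canonical, as in \cite{Sh}. Indeed, points of multiplicity at most two cause no problem, and a triple point is simple unless $u_8$ and $u_{12}$ vanish there to orders at least $4$ and $6$. In the latter case one of the two bounds is attained. The leading term for the weights $(1,2)$ is then a product of three parabolas, not all equal, and has log canonical threshold $\frac12$. We conclude by lemma \ref{growth}, as for type (b).
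\end{proof}

\subsection{Reduction to the four types}

\begin{proposition}\label{reduction}
Let $X_t$, $t\ne0$, be a family of smooth cubics over a punctured arc. After a finite base change and a change of coordinates depending on $t$, the pairs $(X_t,D_{X_t})$ converge to a pair of type (a), (b) or (c). For another such choice they converge to a pair of type (a), (b) or (d).
\end{proposition}

\begin{proof}
By semistable reduction for the GIT quotient $\Mhat$, we may assume that $X_t$ converges in $\cB$ to a semistable point $b$ with closed orbit. If $b\notin E$, it is a cubic with closed orbit \cite{Ki}. So it is of type (a), or it is some $f_{a,\delta}$ with $\delta\neq0$. If $b\in E$, it is a plane sextic with closed orbit. By Shah's classification \cite[Thm.~2.4]{Sh}, either $(\bP^2,\frac12C_g)$ is log canonical, or $g$ is a triple conic. In the first case the limit is of type (b), by proposition \ref{hessdet}.

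Near a point $(a,\delta,0)$ with $(a,\delta)\neq0$, the family \eqref{eqchart} defines a map from $\cA$ to $\cB$. In the remaining cases $b$ is the image of such a point, the triple conic corresponding to $\delta=0$. We claim that this map is transversal to the $\SL(6)$-orbit of $b$.

If $\delta=0$, the $\delta$-direction is transversal to $E$, and $Q\cdot R_8\oplus R_{12}$ is the normal space to the orbit of $Q^3$ among plane sextics. If $\delta\neq0$, we decompose under $\SL(2)$:
\[
\Sym^3\bC^6=R_{12}+2R_8+R_6+3R_4+3R_0,\qquad\mathfrak{gl}_6=R_8+R_6+3R_4+R_2+2R_0 .
\]
By lemma \ref{hesschi}, the stabilizer of $f_{a,\delta}$ preserves the hyperplane $(s=0)$. It thus preserves $T$, whose projective automorphism group is $\PGL(2)$. It contains no shear $M\mapsto M+sm$, because the partials of $J$ are linearly independent. So the tangent space to the orbit contains $R_6+3R_4$, and one copy of $R_8$ which is nonzero modulo $s$. The derivatives of \eqref{eqchart}, together with $f$, supply $R_{12}$, $s\cdot R_8$ and $3R_0$. This proves the claim.

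We may therefore assume that our arc lies in $\cA$ and converges to $(a,\delta,0)$. The limit pair is then of type (c). For $t\neq0$ the element $u(t)$ is semistable, since otherwise the smooth cubic $X_t$ would have a point of $\chi$ in its orbit closure. After a base change and an $\SL(2)$-valued change of coordinates, there is an integer $m$ such that $(t^{-2m}u_8,t^{-3m}u_{12})$ has a semistable limit. We have $m>0$, because the invariants of $u(t)$ tend to $0$. Acting by \eqref{eqaction} with $\tau=t^m$ gives a limit of type (d).
\end{proof}

\section{K-stability of the limit pairs}\label{sK}

For a divisorial valuation $v$ on a Fano variety, let $A(v)$ be its log discrepancy, and let $S(v)$ be the expected vanishing order of the anticanonical class. If $D\sim-2K_X$, the pair $(X,cD)$ is K-semistable exactly when
\begin{equation}\label{eqbeta}
A(v)-c\,v(D)-(1-2c)S(v)\geq0\quad\text{for all }v,
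\end{equation}
and it is K-stable if all these inequalities are strict. The left side is affine in $c$, and at $c=\frac12$ it is the log discrepancy of $(X,\frac12D)$. So we can interpolate between values of $c$, and only one direct computation is needed.

\begin{lemma}\label{chordal}
Let $\Sigma=(I=0)\subset T$. The pair $(T,\frac17\Sigma)$ is K-semistable.
\end{lemma}

\begin{proof}
Note that $\Sigma\sim-K_T$. By \cite{Zh}, it suffices to prove
\begin{equation}\label{eqgoal}
A(v)\geq\tfrac17v(I)+\tfrac67S(v)
\end{equation}
for the $\SL(2)$-invariant divisorial valuations $v$ on $T$.

By the classical theory of binary quartics, the highest weight vectors in the coordinate ring of $T$ are generated by $I$ and by covariants $q_1,q_2,q_3$ of degrees $1,2,3$ and orders $4,4,6$. With suitable normalizations the only relation is
\[
q_3^2=q_2(q_1^2I-4q_2^2).
\]
Hence the highest weight vectors of degree $m$ and order $4\nu m$, where $0\le\nu\le1$, form a space
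\[
q_1^iq_2^jq_3^eI^k\cdot\Sym^d\langle q_2^2,\ q_1^2I\rangle,\qquad j,e\in\{0,1\},
\]
with $d=\frac m2\min(\nu,1-\nu)+O(1)$ and $k=\frac m2\max(0,1-2\nu)+O(1)$. The corresponding isotypic component has dimension $(4\nu m+1)(d+1)$. As $m\to\infty$, the parameter $\nu$ is thus distributed with density $8\nu\min(\nu,1-\nu)$. The averages of $d/m$ and $k/m$ tend to $\frac16$ and $\frac1{24}$.

The filtration defined by $v$ consists of submodules, so it can be computed on highest weight vectors. We have $v(q_1)=0$, since the translates of $q_1$ have no common zero. Choose a basis $\phi_1,\phi_2$ of the pencil $\langle q_2^2,q_1^2I\rangle$ compatible with $v$. Every binary form is a product of linear forms, so the monomials in $\phi_1,\phi_2$ are a compatible basis of each symmetric power. Since $-K_T=\cO(2)$, we obtain
\[
S(v)=\tfrac1{12}v(I)+\tfrac16v(\phi_1\phi_2).
\]
The right side of \eqref{eqgoal} is therefore $\frac3{14}v(I)+\frac17v(\phi_1\phi_2)$.

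The center of $v$ meets the chart $q_1=1$, which is the product of a line and the surface $q_3^2=q_2(I-4q_2^2)$. This surface is the quotient of $\bC^2$ by $\pm1$, through
\[
q_2=y^2,\qquad q_3=yw,\qquad I=w^2+4y^4 .
\]
On $\bC^2$ the function $I$ has log canonical threshold $\frac34$. The function $\phi_1\phi_2$ is a product of two distinct members of the pencil $\langle y^4,w^2\rangle$. It has degree $8$ for the weights $(1,2)$, and its components have multiplicity at most $4$, so its threshold is at least $\min(\frac38,\frac14)=\frac14$. Hence
\[
\tfrac3{14}v(I)+\tfrac17v(\phi_1\phi_2)\leq\bigl(\tfrac3{14}\cdot\tfrac43+\tfrac47\bigr)A(v)=\tfrac67A(v).\qedhere
\]
\end{proof}

\begin{proposition}\label{ranges}
The pair $(X_T,\frac17D_T)$ is K-semistable. The pairs $(X,cD)$ of table \ref{table} are K-semistable in the ranges shown there.
\end{proposition}

\begin{proof}
We use the following result \cite[Prop.~2.11]{LZ}. Let $(V,\Delta)$ be a K-semistable log Fano pair of dimension $n$, with $-(K_V+\Delta)\sim_\bQ rL$, $L$ Cartier, and $0<r\le n+1$. Then the projective cone over $(V,\Delta)$ with respect to $L$ is K-semistable, provided that the divisor at infinity is given the coefficient $1-\frac r{n+1}$. For $(T,\frac17\Sigma)$ we have $n=3$ and $r=\frac{12}7$, so the coefficient is $\frac47$. The resulting pair is $(X_T,\frac17D_T)$.

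By openness, the pairs of types (c) and (d) are K-semistable at $c=\frac17$. A cubic fourfold is K-semistable if and only if it is GIT semistable \cite{Liu}, so the pairs of types (a), (b) and (c) are K-semistable at $c=0$. By proposition \ref{lc}, the pairs of types (a), (b) and (d) satisfy \eqref{eqbeta} at $c=\frac12$. The rest follows by interpolation.
\end{proof}

\section{Stable limits and the period map}\label{sKSBA}

By \cite[Thm.~2]{KX}, the variety $\cM_+$ is projective and independent of $\epsilon\ll1$. For the pairs which it parametrizes, $K_X+\frac12D\sim_\bQ0$, the divisor $D$ is $\bQ$-Cartier and ample, and $(X,(\frac12+\epsilon)D)$ is slc. We now place $\cM_+$ between the Baily--Borel compactification and a toroidal one.

\begin{proposition}\label{toBB}
The period map extends to a morphism $\cM_+\to\cP^*$.
\end{proposition}

\begin{proof}
Take a finite normal cover $S\to\cM_+$ which carries a family $(\cX,\cD)$. For sufficiently divisible $m$, the divisor $m(2K_{\cX/S}+\cD)$ is the pull-back of a line bundle $N$ on $S$. Over the general cubics, the correspondence $\vartheta_f\leftrightarrow\sigma_f^4$ identifies $N$ with $4m\lambda$. By corollary \ref{kltlocus}, this identification extends along every arc in $S$ whose generic point is a general cubic. Since $S$ is normal, the sections of the very ample bundle $4m\lambda$ on $\cP^*$ give regular sections of $N$, and they have no common zero. Hence $S\to\cP^*$ is a morphism. It descends to $\cM_+$, which is normal.
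\end{proof}

Fix a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index. Let $\cT$ be a smooth projective toroidal compactification of $\bD/\Gamma'$, defined by a $\Gamma$-admissible fan, whose boundary $\partial\cT$ has simple normal crossings \cite{AMRT}. The next lemma is an infinitesimal Torelli statement for stable limits. Its proof adapts to logarithmic degenerations an argument of Ambro \cite{Am} for klt Calabi--Yau pairs.

\begin{lemma}\label{torelli}
Let $S$ be a smooth variety, $Z=(t=0)$ a smooth irreducible divisor, and $(\cX,\cD)\to S$ a family of the above stable pairs whose fibers over $S\setminus Z$ are general cubics with their Hessians. Assume that the period map lifts to a morphism $S\to\cT$. Let $\xi$ be a vector field on $S$ tangent to $Z$, whose image under
\[
T_S(-\log Z)\to T_\cT(-\log\partial\cT)
\]
vanishes along $Z$. Then the moduli map of the stable pairs is constant on the general integral curve of $\xi|_Z$.
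\end{lemma}

\begin{proof}
We may shrink $S$ around a general point of $Z$. We may also pass to finite covers, since logarithmic vector fields lift to them near such a point. So we can assume that $S$ is affine, and that $\vartheta_f$, multiplied by a function on $S$, is a relative bicanonical form $\vartheta$ on $\cX$ with divisor $-\cD$.

The fibers are slc, and $D$ has coefficient greater than $\frac12$. Hence there is an open set $\cX^\circ\subset\cX$, whose complement has codimension at least two in every fiber, at each point of which one of the following holds:
\begin{itemize}
\item[-] $\cX$ and $\cD$ are smooth over $S$;
\item[-] $\cX$ has \'etale local equation $xy=t^k$, and the point is not on $\cD$.
\end{itemize}
Consider the normal double cover of $\cX$ on which $\vartheta$ has a square root $\nu$. Over $\cX^\circ$ it is branched exactly along $\cD$. Let $\cY$ be a log resolution of it which is toroidal over $\cX^\circ$, and let $\cY^\circ$ be the preimage of $\cX^\circ$. After shrinking $S$, the map $\pi:\cY\to S$ is log smooth with respect to $Z$ and its preimage. The pair $(\cX,\frac12\cD+\cX_Z)$ is log canonical, and klt over $S\setminus Z$. So $\nu$ is a section of $\Omega^4_{\cY/S}(\log)$, and it generates this sheaf on $\cY^\circ$.

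By \cite[\S2]{St}, the sheaves $R^q\pi_*\Omega^{4-q}_{\cY/S}(\log)$ are the graded pieces of the canonical extension of $R^4\pi_*\bC$. The Gauss--Manin connection acts on them by cup product with the logarithmic Kodaira--Spencer class $\kappa$. Pushing forward along the lift of $\psi$ gives a morphism of variations of Hodge structure $\Sym^2H^2(F)\to H^4(Y)$ over $S\setminus Z$. By proposition \ref{volume} it is an isomorphism on the lines of type $(4,0)$. By semisimplicity it is a projection onto a direct summand followed by the inclusion of a direct summand. It is therefore also an isomorphism on the canonical extensions of these lines.

The connection on $\cT$ has logarithmic poles. So the hypothesis on $\xi$ shows that $\nabla_\xi\sigma$ is divisible by $t$, for a generator $\sigma$ of the Hodge line pulled back from $\cT$. It follows that
\[
\kappa(\xi)\cup\nu\in t\cdot H^1\bigl(\cY,\Omega^3_{\cY/S}(\log)\bigr).
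\]
On $\cY^\circ$, contraction with $\nu$ identifies $T_{\cY/S}(-\log)$ with $\Omega^3_{\cY/S}(\log)$. Thus $\kappa(\xi)|_{\cY^\circ}$ is divisible by $t$, and its restriction to the subscheme $(t=0)$ vanishes. In other words, $\xi$ lifts to a logarithmic vector field along this subscheme of $\cY^\circ$.

Restrict the lift to those components which dominate components of $\cX_Z$, and average it over the covering involution. We get a lift of $\xi|_Z$ to the normalization of $\cX_Z^\circ$, tangent to the conductor and to the branch divisor $\cD$. It extends over the missing set of codimension two to the whole normalization of $\cX_Z$. This variety is proper over $Z$, so the flow identifies the normalized fibers, together with their boundaries, along a general integral curve of $\xi|_Z$.

Finally, a stable pair is determined by its normalization and by an involution of the normalized conductor which preserves the different \cite[Thm.~5.13]{Ko}. The conductor with its different has ample log canonical class, so there are finitely many such involutions. The moduli map is therefore constant on the curve.
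\end{proof}

\begin{proposition}\label{fromtor}
Some toroidal compactification of $\cP$ admits a morphism to $\cM_+$ extending the inverse of the period map.
\end{proposition}

\begin{proof}
Let $G$ be the normalized graph of $\cT\dashrightarrow\cM_+$, and let $Z$ be an exceptional prime divisor of $p:G\to\cT$. We claim that $Z$ has log discrepancy $0$ with respect to $(\cT,\partial\cT)$. (For the role of log discrepancies in this context, compare \cite{Od}.)

Near a general point of $Z$, choose a finite cover $S$ of $G$ as in lemma \ref{torelli}. If the claim fails, the map $T_S(-\log Z)\to T_\cT(-\log\partial\cT)$ has a kernel along $Z$. This kernel contains an element $\xi$ which induces a nonzero vector field on $Z$. Indeed, if $p(Z)\subset\partial\cT$, then $t\partial_t$ is not in the kernel, so any nonzero element will do. Otherwise we take $\xi$ tangent to the fibers of $Z\to\cT$. The integral curves of $\xi|_Z$ are contracted in $\cT$ and, by lemma \ref{torelli}, in $\cM_+$. This contradicts the finiteness of $G\to\cT\times\cM_+$.

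So all exceptional divisors of $p$ define monomial valuations of $(\cT,\partial\cT)$. Since $\cT$ is smooth, there is an effective exceptional divisor $Z'$ on $G$ with $-Z'$ relatively ample. We may take it invariant under $\Gamma/\Gamma'$. For large divisible $m$, the variety $G$ is the blow-up of the ideal $p_*\cO_G(-mZ')$. This ideal is defined by inequalities on monomial valuations, so it is monomial. Hence $G$ is the toroidal compactification given by a $\Gamma$-admissible refinement of the fan. Its quotient by $\Gamma/\Gamma'$ has the required property.
\end{proof}

\section{Proof of the main results}\label{sproofs}

\subsection{Proof of Theorem \ref{main1}}
Choose an arc $f_t$ through the equation of $X$, general for $t\neq0$. By \eqref{eqvol}, the pairs $(X_t,\frac12D_{X_t})$ with $t\ne0$ have finite volume $\doteq\|\sigma_{f_t}\|^4$, and so they are klt. The theorem follows by comparing lemmas \ref{growth} and \ref{hodgenorm}. \qed

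\subsection{Proof of Theorem \ref{main2}}
Part iv) follows from propositions \ref{reduction} and \ref{ranges}, because the K-moduli space is separated.

Let $\cM^\circ\subset\Mhat$ be the union of $\cM$ with a sufficiently small dense open subset of the exceptional divisor. By (P1) and (P3), $\cM^\circ$ is an open subset of $\cP$ whose complement has codimension at least two. The pairs over $\cM^\circ$ are K-semistable at $c=0$. They are klt at $c=\frac12$, by Theorem \ref{main1} and lemma \ref{voldet}. So they are K-stable for $0<c<\frac12$. They are pairwise non-isomorphic, since $h_g$ determines $C_g$. By Zariski's main theorem, $\cM^\circ\to\cM_c$ is an open embedding.

Its complement also has codimension at least two. Indeed, by iv) it is covered by the images of four sets: $\Mbar\setminus(\cM\cup\chi)$, the special pairs of type (b), the pairs of type (c), and the pairs of type (d). These images have dimensions at most $3$, $18$, $1$ and $18$. Consequently $\cM_c$ is the $\Proj$ of the section ring of its CM line bundle on $\cM^\circ$, or equivalently on $\cP$.

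We compute this bundle on the preimage of $\cM^\circ$ in $\cB$. Let $L$ and $\mathsf h$ be the hyperplane classes of $\bP^{55}$ and $\bP^5$. The universal cubic $\cX$ has class $3\mathsf h+L$. By proposition \ref{hessdet}, the divisor $\cD$ has class $6\mathsf h+6L-2E$ on $\cX$. Hence
\[
-(K_{\cX/\cB}+c\cD)=(3-6c)\mathsf h-(1+6c)L+2cE .
\]
The CM class is minus the push-forward of the fifth power of this class, namely
\begin{equation}\label{eqCM}
6(3-6c)^4\bigl((2+16c)L-5cE\bigr).
\end{equation}
Along an arc transversal to $E$ at a general point, $t^{-2}H_{f_t}$ has a klt limit. So $\vol(f_t,H_{f_t})\asymp|t|^{-2}$, and $\|\sigma_{f_t}\|\asymp|t|^{-1/2}$ by \eqref{eqvol}. As $\sigma_f$ has degree $-2$ in $f$, this gives $\lambda=2L-\frac12E$. The group $\PGL(6)$ acts freely at a general point of $E$, so $E$ is the pull-back of $\cC$. Thus \eqref{eqCM} is a positive multiple of
\[
(1+8c)\lambda+(\half-c)\,\cC ,
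\]
which proves the formula for $\cM_c$.

Next let $\Pi$ be one of the intervals $(0,\frac17)$, $(\frac17,\frac12)$, and let $c\in\Pi$. Every point of $\cM_c$ is represented by a pair which is K-semistable for all coefficients in $\Pi\cup\{\frac17\}$. Consider its degeneration to the K-polystable pair for the coefficient $c$. The Futaki invariant of this degeneration is, up to a positive factor, an affine function of the coefficient. It is nonnegative on $\Pi$ and vanishes at $c$, so it vanishes identically. By \cite[Lemma~3.1]{LWX}, the K-polystable pair is K-semistable on $\Pi\cup\{\frac17\}$. By openness, so is every pair degenerating to it. Hence $\cM_c$ does not depend on $c\in\Pi$, and it maps to $\cM_{1/7}$.

For small $c$ the class \eqref{eqCM} is ample on $\Mhat$, which proves i). For $c$ close to $\frac12$ it is ample on $\Phat$, by (P2). Together with proposition \ref{lc} and corollary \ref{kltlocus}, this proves ii).

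The pairs of types (c) and (d) all map to the point $o\in\cM_{1/7}$ given by \eqref{eqwall}. At a point represented by a pair of type (a) or (b), the preceding argument applies with $\Pi=(0,\frac12)$. So the two morphisms to $\cM_{1/7}$ are isomorphisms near such a point. That point cannot be $o$, because the cone $X_T$ is not K-semistable. Thus the fiber of $\Mhat$ over $o$ is the strict transform of $\chi$, and the fiber of $\Phat$ is the locus of pairs of type (d). Both morphisms are small, and $\cC$ is relatively anti-ample for one and relatively ample for the other. This proves iii). \qed

\subsection{Proof of Theorem \ref{main3}}
By propositions \ref{toBB} and \ref{fromtor}, the natural map from some toroidal compactification of $\cP$ to $\cP^*$ factors through the normal variety $\cM_+$. In particular $\cM_+$ contains $\cP$ as an open subset. By a theorem of Alexeev--Engel \cite[Thm.~7.18]{AE}, a normal compactification of a type IV arithmetic quotient which lies between a toroidal compactification and the Baily--Borel compactification is semitoroidal. \qed

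\section{Further remarks}\label{sremarks}

\subsection{Cubic threefolds}
Let $V=(f=0)\subset\bP^4$ be a cubic threefold, and let $X=(f+x_5^3=0)$ be the associated cyclic fourfold. The Hessian of $X$ is $6x_5H_f$. So $(X,\frac12D_X)$ is the crepant pull-back of
\[
\bigl(\bP^4,\ \tfrac56V+\half(H_f=0)\bigr).
\]
The fourfold $X$ has simple singularities exactly when $V$ is GIT stable \cite[\S8.1]{La09}. By Theorem \ref{main1}, a cubic threefold is therefore stable if and only if this log Calabi--Yau pair is klt.

\subsection{Plane sextics}
Although $X_\omega=\Sym^2\bP^2$, a general pair of type (b) is not the symmetric square of $(\bP^2,C_g)$. The latter has equation $g_0g_6=0$, whereas ours has equation $g_3^2=4g_1g_5$. The two are related through the fourfold $W$ of lemma \ref{voldet}, and this relation is crepant only for $c=\frac12$. This is why the triple conic is replaced at $c=\frac17$ here, and at $c=\frac14$ in \cite{ADL}. For the same reason, the semifan of Theorem \ref{main3} need not restrict on $\cC$ to the one found in \cite{AET}. Its explicit description remains open.

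\begin{thebibliography}{AMRT}

\bibitem[AE]{AE} V. Alexeev and P. Engel, \emph{Compact moduli of K3 surfaces}, Ann. of Math. \textbf{198} (2023).

\bibitem[AET]{AET} V. Alexeev, P. Engel and A. Thompson, \emph{Stable pair compactification of moduli of K3 surfaces of degree 2}, J. Reine Angew. Math. \textbf{799} (2023).

\bibitem[Am]{Am} F. Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005).

\bibitem[ABB]{ABB} K. Ascher, D. Bejleri, H. Blum, K. DeVleming, G. Inchiostro, Y. Liu and X. Wang, \emph{Moduli of boundary polarized Calabi--Yau pairs}, arXiv:2307.06522.

\bibitem[ADL]{ADL} K. Ascher, K. DeVleming and Y. Liu, \emph{Wall crossing for K-moduli spaces of plane curves}, Proc. Lond. Math. Soc. \textbf{128} (2024).

\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.

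\bibitem[BD]{BD} A. Beauville and R. Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris \textbf{301} (1985).

\bibitem[BJ]{BJ} S. Boucksom and M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. \textbf{4} (2017).

\bibitem[BFP]{BFP} D. Bricalli, F. F. Favale and G. P. Pirola, \emph{On the Hessian of cubic hypersurfaces}, arXiv:2305.10871.

\bibitem[GK]{GK} F. Gounelas and A. Kouvidakis, \emph{Geometry of lines on a cubic fourfold}, arXiv:2109.08493.

\bibitem[Ha]{Ha} B. Hassett, \emph{Special cubic fourfolds}, Compos. Math. \textbf{120} (2000).

\bibitem[Ik]{Ik} A. Ikeda, \emph{The double cover of cubic surfaces branched along their Hessian}, arXiv:1012.4242.

\bibitem[Ki]{Ki} F. Kirwan, \emph{Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. \textbf{122} (1985).

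\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[KX]{KX} J. Koll\'ar and C. Xu, \emph{Moduli of polarized Calabi--Yau pairs}, arXiv:1906.05907.

\bibitem[La09]{La09} R. Laza, \emph{The moduli space of cubic fourfolds}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[La10]{La10} R. Laza, \emph{The moduli space of cubic fourfolds via the period map}, Ann. of Math. \textbf{172} (2010).

\bibitem[LO]{LO} R. Laza and K. O'Grady, \emph{Birational geometry of the moduli space of quartic K3 surfaces}, Compos. Math. \textbf{155} (2019).

\bibitem[LWX]{LWX} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[Liu]{Liu} Y. Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. \textbf{786} (2022).

\bibitem[LZ]{LZ} Y. Liu and Z. Zhuang, \emph{On the sharpness of Tian's criterion for K-stability}, Nagoya Math. J. \textbf{245} (2022).

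\bibitem[Lo03]{Lo03} E. Looijenga, \emph{Compactifications defined by arrangements, II: locally symmetric varieties of type IV}, Duke Math. J. \textbf{119} (2003).

\bibitem[Lo09]{Lo09} E. Looijenga, \emph{The period map for cubic fourfolds}, Invent. Math. \textbf{177} (2009).

\bibitem[Od]{Od} Y. Odaka, \emph{Semi-toric and toroidal compactifications as log minimal models, and applications to weak K-moduli}, arXiv:2203.09120.

\bibitem[Pa]{Pa} S. G. Park, \emph{The GIT stability and Hodge structures of hypersurfaces via minimal exponent}, preprint, 2025.

\bibitem[Sh]{Sh} J. Shah, \emph{A complete moduli space for K3 surfaces of degree 2}, Ann. of Math. \textbf{112} (1980).

\bibitem[St]{St} J. Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in: Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[Vo]{Vo} C. Voisin, \emph{Th\'eor\`eme de Torelli pour les cubiques de $\bP^5$}, Invent. Math. \textbf{86} (1986).

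\bibitem[Xu]{Xu} C. Xu, \emph{K-stability of Fano varieties}, Cambridge Univ. Press, 2025.

\bibitem[Zh]{Zh} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. \textbf{226} (2021).

\end{thebibliography}
\end{document}
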